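# Constant-Factor Approximations for Chordal and Distance-Hereditary Vertex Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic polynomial-time approximation algorithms with ratio 47 for Weighted Chordal Vertex Deletion and ratio 235 for Weighted Distance-Hereditary Vertex Deletion. The best previous ratios were $O(\log^2 n)$ and $O(\log^3 n)$, and the existence of a constant ratio was open for both problems. As in an observation of Boral, Cygan, Kociumaka and Pilipczuk about Cluster Vertex Deletion, every undeleted vertex imposes a Vertex Cover constraint around itself. We couple such constraints through a fractional elimination order and round the resulting linear program.

## 1. Introduction

Let $\mathcal C$ be a hereditary graph class. In *weighted vertex deletion to $\mathcal C$*, the input is an $n$-vertex graph $G=(V,E)$ with weights $\omega:V\to\mathbb Q_{\ge0}$. The goal is a minimum-weight set $S$ with $G-S\in\mathcal C$. We write $\mathrm{opt}$ for this minimum.

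A *hole* is an induced cycle of length at least four. A graph is *chordal* if it has no hole. It is *distance-hereditary* if every connected induced subgraph preserves distances. It is *Ptolemaic* if it has both properties.

### Previous results

For Chordal Vertex Deletion, Jansen and Pilipczuk [12] obtained ratio $O(\mathrm{opt}^2\log\mathrm{opt}\log n)$, and Kim and Kwon [14] obtained $O(\mathrm{opt}\log\mathrm{opt})$, both with unit weights.

Agrawal, Lokshtanov, Misra, Saurabh and Zehavi [3] obtained ratio $O(\log^2 n)$ for weighted chordal deletion and $O(\log^3 n)$ for weighted distance-hereditary deletion. They asked whether constant ratios are possible.

Ahn, Kim and Lee [4] made progress on this question with a 68-approximation for Ptolemaic deletion. They note that even ratio $O(\log n)$ was unknown for chordal deletion. To our knowledge, these are the best previous bounds.

### New results

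We answer the question affirmatively for both classes.

**Theorem 1.** Weighted vertex deletion has a deterministic polynomial-time approximation algorithm with ratio

- (a) 47 for chordal graphs;
- (b) 47 for Ptolemaic graphs;
- (c) 235 for distance-hereditary graphs.

### Method

Boral et al. [7] associate with a vertex $v$ an auxiliary graph $H_v$, whose edges are the pairs that form an induced three-vertex path with $v$. On $N(v)$, this graph is the complement of $G[N(v)]$. They observe that a cluster deletion set avoiding $v$ must contain a vertex cover of $H_v$.

For chordal deletion, a similar statement holds for a suitable order. Put the deleted vertices first, followed by a perfect elimination order of the rest. If $v$ is kept, then *the neighbours preceding $v$ form a vertex cover of $H_v[N(v)]$*. Our linear program has a fractional version of this cover for every $v$.

We round in three steps.

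1. Delete the vertices of large LP value. For each remaining $v$, the neighbours that are not close to being in its cover induce a bipartite subgraph of $H_v$. This gives $v$ two *sides*.
2. Take one directed cut in a network whose nodes are these sides.
3. Decompose what remains by clique cutsets and universal vertices. In each final piece, one ball-growing cut hits every hole.

We then reduce the distance-hereditary problem to this rounding theorem by adding edges chosen according to the LP solution.

Several ingredients have precedents. Orientation variables for feedback problems were used by Chekuri and Madan [9] and in [4], with rounding thresholds just above $1/2$. Orientations whose out-neighbourhoods are cliques go back to Skrien [15]. The hub decomposition of Aboulker, Aubian and Charbit [1] guided Section 5. Lemma 12 is a weighted variant of a result on locally chordal graphs by Abrishami, Knappe and Kobler [2]. We prove all the statements of this kind that we need.

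## 2. Preliminaries

We write $x(U)=\sum_{v\in U}x_v$. The set $N(U)$ consists of the vertices outside $U$ with a neighbour in $U$, and $N[U]=U\cup N(U)$.

An *arc* $uv$ is an ordered pair of adjacent vertices. A *turn* $(u,v,w)$ is an induced three-vertex path with *centre* $v$. A walk is *straight* if every three consecutive vertices form a turn.

A *hub* of a hole is a vertex outside it that is adjacent to all its vertices. A vertex is *universal* if it is adjacent to all other vertices. A *clique cutset* is a clique, possibly empty, whose removal leaves a disconnected graph. A clique cutset can be found in polynomial time if one exists [16].

A linear order $\prec$ *violates* the turn $(u,v,w)$ if $v\prec u$ and $v\prec w$. A graph is chordal if and only if it has an order that violates no turn, called a *perfect elimination order* [10].

We often use two elementary facts.

- **(F1)** Suppose two nonadjacent neighbours of $z$ are joined by a path whose interior avoids $N[z]$. Then $z$ and some vertices of that path form a hole.
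- **(F2)** Suppose $z$ lies outside an induced path and is adjacent to both its ends, but not to all its vertices. Then $z$ and a subpath form a hole.

We also use the standard local-ratio reduction [6].

**Lemma 2.** Let $\mathcal O$ be a fixed finite family of graphs outside $\mathcal C$, each with at most $r$ vertices. An $r$-approximation for inputs with no induced member of $\mathcal O$ yields an $r$-approximation for all inputs.

*Proof.* While some induced member of $\mathcal O$ has only positive weights, subtract its minimum weight from each of its vertices. Let $\Lambda$ be the sum of these minima and let $\omega'$ be the final weights. Then $\mathrm{opt}(G,\omega)\ge\Lambda+\mathrm{opt}(G,\omega')$.

Delete the vertices with $\omega'(v)=0$, and run the given algorithm on the rest with weights $\omega'$. The total $\omega$-weight deleted is at most $r\Lambda+r\cdot\mathrm{opt}(G,\omega')$. ∎

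## 3. The linear program

The program $\mathrm{LP}(G)$ has a variable $x_v\ge0$ for each vertex and a variable $p_{uv}\ge0$ for each arc. It minimizes $\omega\cdot x$ subject to
$$p_{uv}+p_{vu}=1\quad\text{for every edge }uv,\qquad x(C)\ge1\quad\text{for every hole }C,$$
and the following *local inequalities*. Each is imposed for every choice of distinct vertices forming the listed turns.

| | Turns | Inequality |
|---|---|---|
| (L1) | $(u,v,w)$ | $p_{vu}+p_{vw}\le1+x_v$ |
| (L2) | $(a,v,b),(a,v,c),(b,v,c)$ | $p_{va}+p_{vb}+p_{vc}\le1+2x_v$ |
| (L3) | $(a_i,v_i,v_j)$ for all distinct $i,j\in\{1,2,3\}$ | $\sum_i p_{v_ia_i}\le1+\sum_i x_{v_i}$ |
| (L4) | $(c,v,b),(c,v,w),(u,v,b),(v,w,d),(v,u,d)$ | $p_{vc}+p_{vb}+p_{wd}\le1+2x_v+x_u+x_w$ |
| (L5) | $(c,a,a'),(c,t,a')$ | $p_{tc}+p_{aa'}\le1+x_t+x_a$ |
| (L6) | $(c,a,a'),(c,t,a'),(c,b,b'),(c,t,b'),(a,c,b)$ | $p_{tc}+p_{aa'}+p_{bb'}\le1+x_t+x_a+x_b+x_c$ |

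The intended meaning of $p_{uv}=1$ is $u\prec v$. The first two inequalities can be rewritten as
$$p_{uv}+p_{wv}\ge1-x_v,\qquad p_{av}+p_{bv}+p_{cv}\ge2(1-x_v).$$
These are the edge and triangle inequalities for a vertex cover of $H_v[N(v)]$, required only to the extent that $v$ is kept.

**Lemma 3.** Fix an order $\prec$. Set $p_{uv}=1$ if $u\prec v$, and $p_{uv}=0$ otherwise. Fix one local inequality, and *mark* the centres of those of its listed turns that are violated. Then the inequality holds for every nonnegative $x$ that is at least 1 on the marked vertices.

*Proof.* (L1) and (L2) are immediate.

For (L3), suppose $v_i$ is unmarked and $v_i\prec a_i$. Then $v_i$ is the last of $v_1,v_2,v_3$. This happens for at most one $i$.

(L4) is trivial if $v$ is marked. Otherwise $p_{vc}+p_{vb}\le1$, so we may assume that $u,w$ are unmarked and $w\prec d$. The turn $(v,w,d)$ gives $v\prec w\prec d$. The turn $(v,u,d)$ then gives $v\prec u$. The turns $(c,v,w)$ and $(u,v,b)$ now give $p_{vc}=p_{vb}=0$.

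For (L5), suppose $a,t$ are unmarked and $a\prec a'$. Then $c\prec a\prec a'$, so the turn $(c,t,a')$ gives $p_{tc}=0$.

For (L6), discard each term on the left whose first index is marked, since the corresponding $x$-term pays for it. Among the remaining terms, $p_{tc}=1$ excludes the others, as in (L5). If $p_{aa'}$ and $p_{bb'}$ both remain and equal 1, then $c\prec a$ and $c\prec b$, so $c$ is marked. ∎

Let $S$ be a chordal deletion set. Order $S$ first, followed by a perfect elimination order of $G-S$. Every violated turn has its centre in $S$. By Lemma 3, the indicator vector of $S$ extends to a feasible solution, so the LP value is at most $\mathrm{opt}$.

The hole inequalities can be separated in polynomial time. For each turn $(u,v,w)$, compute a minimum $x$-weight $u$–$w$ path whose interior avoids $N[v]$, and apply (F1). Hence the LP is solvable in polynomial time [11], and Theorem 1(a) follows from the next theorem.

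**Theorem 4 (rounding).** Given a rational feasible solution $(x,p)$ of $\mathrm{LP}(G)$, one can find in polynomial time a set $X$ such that $G-X$ is chordal and $\omega(X)\le47\,\omega\cdot x$.

Sections 4–6 prove Theorem 4. Fix $(x,p)$ and put
$$\varepsilon=\frac1{47},\qquad \theta=\frac{1+5\varepsilon}{3},\qquad \alpha=\frac12+2\varepsilon,\qquad \beta=1-\theta,\qquad \gamma=\beta-\alpha-2\varepsilon=\frac{13}{282}.$$
Let
$$X_0=\{v:x_v\ge\varepsilon\},\qquad G_0=G-X_0,\qquad M=\sum_{v\notin X_0}\omega(v)x_v.$$
Every hole of $G_0$ has more than 47 vertices.

## 4. Cutting the walks along which $p$ rises

In this section we work in $G_0$. For a turn $(u,v,w)$, inequality (L1) reads
$$p_{vw}\le p_{uv}+x_v. \tag{1}$$
Thus $p$ can rise only slowly along a straight walk. We will hit all straight walks on which it rises from at most $\alpha$ to at least $\beta$.

Define $N^*(v)=\{u\in N(v):p_{vu}>\theta-\varepsilon\}$. By (1),
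$$\text{if $(u,v,w)$ is a turn and $p_{vw}>\theta$, then $v\in N^*(u)$.} \tag{2}$$

**Lemma 5.** The set $N^*(v)$ can be partitioned into two cliques, possibly empty.

*Proof.* We show that the complement of $G_0[N^*(v)]$ has no induced odd cycle, and hence is bipartite. A triangle would violate (L2), because $3(\theta-\varepsilon)=1+2\varepsilon$. An induced 5-cycle would give a 5-hole in $G_0$. A longer induced odd cycle contains two disjoint edges with no edge between them, and these give a 4-hole in $G_0$. ∎

Fix such a partition for every $v$, and call its two parts the *sides* of $v$.

A *link* is a quadruple $(a,u,v,b)$ such that $(a,u,v)$ and $(u,v,b)$ are turns, $p_{ua}>\theta$, and $p_{vb}>\theta$. The reverse of a link is a link. By (2), the vertices $a,v$ lie in different sides of $u$, and $u,b$ lie in different sides of $v$.

Define a directed multigraph $D$ with two nodes for each vertex $v$, one per side. Both nodes have *length* $x_v$. Each link $(a,u,v,b)$ is a directed edge of $D$:

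- its tail is the side of $u$ containing $v$, which is the side not containing $a$;
- its head is the side of $v$ containing $b$.

A walk in $D$ need not correspond to a straight walk. The next lemma shows that it can be shortened to one.

**Lemma 6 (shortcuts).** Suppose the head of the link $(a,u,v,b)$ is the tail of the link $(c,v,w,d)$. Then either $(u,v,w)$ is a turn, or $(a,u,w,d)$ is a link from the tail of the first link to the head of the second.

*Proof.* The vertices $b,w$ lie in one side of $v$, and $u,c$ lie in the other. In particular $u\ne w$ and $b\ne c$.

Assume $(u,v,w)$ is not a turn, so $uw$ is an edge. Since $cw$ and $ub$ are non-edges, $u\ne c$ and $b\ne w$. Sides are cliques, so $uc$ and $bw$ are edges. Therefore $bc$ is a non-edge, since otherwise $u,w,b,c$ would be a 4-hole. Hence $(c,v,b)$ is a turn.

The vertex $d$ lies outside $N[v]$, so $u,v,w,b,c,d$ are distinct. If $ud$ were an edge, then $(v,u,d)$ would be a turn. Inequality (L4) would give $1+5\varepsilon=3\theta<1+4\varepsilon$, which is false. So $(u,w,d)$ is a turn.

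The same argument, applied to the reversed links $(d,w,v,c)$ and $(b,v,u,a)$, shows that $(w,u,a)$ is a turn. Thus $(a,u,w,d)$ is a link. Its tail is the side of $u$ not containing $a$, and its head is the side of $w$ containing $d$, as required. ∎

Call a link $(a,u,v,b)$ *low* if $p_{au}\le\alpha$, and *high* if $p_{vb}\ge\beta$. A *source* is the head of a low link. A *sink* is the tail of a high link.

**Lemma 7.** Every directed walk in $D$ from a source to a sink has total node length greater than $\gamma$. This includes one-node walks.

*Proof.* Add a low link at the start and a high link at the end. Apply the shortcuts of Lemma 6 as long as possible. Each shortcut removes an inner node and keeps the first link low and the last link high.

Let the final links be $(a_i,u_{i-1},u_i,b_i)$ for $1\le i\le k$. Then $a_1,u_0,\dots,u_k,b_k$ is a straight walk. Summing (1) along it gives
$$\beta-\alpha\le\sum_{i=0}^k x_{u_i}<2\varepsilon+\sum_{i=1}^{k-1}x_{u_i}.$$
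The last sum is at most the length of the original walk. ∎

**Lemma 8.** One can find in polynomial time a set $X_1\subseteq V(G_0)$ with $\omega(X_1)\le2M/\gamma$ and the following property. In $G_1=G_0-X_1$, no straight walk begins with an arc of $p$-value at most $\alpha$ and ends with an arc of $p$-value at least $\beta$.

*Proof.* For a node $z$ of $D$, write $x_z$ for its length. Let $\delta(z)$ be the minimum length of a path from a source to $z$, counting both ends. Ignore unreachable nodes. For $\rho\in[0,\gamma]$, *select* the nodes with
$$\delta(z)-x_z\le\rho<\delta(z).$$
By Lemma 7, every source–sink walk has a node with $\delta>\rho$. Its first such node is selected.

Let $X_1$ consist of the vertices with a selected side. For uniform $\rho$, a vertex $v$ lies in $X_1$ with probability at most $2x_v/\gamma$. Only $O(n)$ different sets arise, and we take the lightest.

Suppose $G_1$ has a walk of the forbidden kind, and let $v_0,\dots,v_m$ be a shortest one. All its arcs except the first and last have values in $(\alpha,\beta)$. Since $\beta-\alpha>2\varepsilon$, inequality (1) gives $m\ge4$. For $1\le i\le m-2$ we have
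$$p_{v_iv_{i-1}}>1-\beta=\theta,\qquad p_{v_{i+1}v_{i+2}}>\alpha>\theta,$$
so $(v_{i-1},v_i,v_{i+1},v_{i+2})$ is a link.

These links form a walk in $D$ whose first link is low and whose last link is high. Its inner nodes form a source–sink walk, so one of them is selected. Hence some $v_i$ lies in $X_1$, a contradiction. ∎

## 5. The structure of the remaining graph

In this section we work in $G_1$. An arc is *forced* if it is the first arc of a straight walk whose last arc has value at least $\beta$. One-arc walks are allowed. An arc is *open* if its reverse is not forced.

The definitions and Lemma 8 give three properties.

- **(P1)** A forced arc has value greater than $\alpha$. Since $\alpha>1/2$, forced arcs are open.
- **(P2)** If $(u,v,w)$ is a turn and $vw$ is forced, then $uv$ is forced.
- **(P3)** An open arc has value greater than $\theta$.

By (P2), every hole is of one of two kinds. It is *forced* if it has a direction in which all its arcs are forced. Otherwise it is *free*, and all its arcs are open in both directions. In particular, **every hole has a direction in which all its arcs are open**.

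**Lemma 9.** If $t$ is a hub of a hole $C$, then $p_{tc}<1/2$ for every $c\in C$.

*Proof.* Let $b',b,c,a,a'$ be consecutive on $C$, in the forced direction if there is one. If $C$ is forced, (L5) and (P1) give
$$p_{tc}<1+2\varepsilon-\alpha=\tfrac12.$$
If $C$ is free, (L6) and (P3) give
$$p_{tc}<1+4\varepsilon-2\theta=\tfrac{1+2\varepsilon}{3}<\tfrac12.\qquad∎$$

**Lemma 10.** Let $C$ be a hole, and let $tb$ be an open arc with $t,b\notin C$. If $t$ has both a neighbour and a non-neighbour on $C$, then $t$ and $b$ have a common neighbour on $C$.

*Proof.* Suppose not. Choose consecutive vertices $c_0,\dots,c_{k+1}$ of $C$, with $k\ge1$, such that $t$ is adjacent to $c_1,\dots,c_k$ but not to $c_0$ or $c_{k+1}$. Possibly $c_0=c_{k+1}$.

The walks $b,t,c_1,c_0$ and $b,t,c_k,c_{k+1}$ are straight. Since $bt$ is not forced, (P2) shows that neither $c_1c_0$ nor $c_kc_{k+1}$ is forced. These arcs run in opposite directions on $C$, so $C$ is free. By (P3),
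$$p_{c_1c_0}>\theta,\qquad p_{c_kc_{k+1}}>\theta,\qquad p_{tb}>\theta.$$

- If $k=1$, then by (2) the pairwise nonadjacent vertices $c_0,c_2,t$ lie in $N^*(c_1)$. This contradicts Lemma 5.
- If $k=2$, apply (L3) to the triangle $c_1,c_2,t$ with outer vertices $c_0,c_3,b$. It gives $3\theta<1+3\varepsilon$, which is false.
- If $k\ge3$, then $c_1$ and $c_k$ are nonadjacent, because $k<|C|$. By (2), the pairwise nonadjacent vertices $c_1,c_k,b$ lie in $N^*(t)$. This contradicts Lemma 5. ∎

**Lemma 11 (structure).** Let $J$ be an induced subgraph of $G_1$ with no clique cutset and no universal vertex. Then:

- (a) no hole of $J$ has a hub in $J$;
- (b) every hole $C$ of $J$ satisfies $N_J[C]=V(J)$.

*Proof.* All neighbourhoods are taken in $J$.

**(a)** Suppose $t$ is a hub of a hole. Choose an inclusion-maximal set $A\subseteq N(t)$ such that $J[A]$ contains a hole and has no clique cutset. We will find two holes, each containing a hub of the other.

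*Step 1: a path outside $A$.* Since $t$ is not universal, $J-(A\cup\{t\})$ has a component $B$. The set $N(B)\cap A$ is not a clique. Otherwise $N(B)$ would be a clique separating $B$ from the nonempty set $A\setminus N(B)$.

Choose a smallest connected set $R\subseteq B$ such that $N(R)\cap A$ contains two nonadjacent vertices $s,s'$. By minimality, $R=\{r_1,\dots,r_m\}$ is the interior of an induced path
$$P=s,r_1,\dots,r_m,s'.$$

*Step 2: a hole through $t$.* We claim that $J[A\cup R]$ has no clique cutset. Let $Q$ be a clique. The graph $J[A\setminus Q]$ is nonempty and connected. Moreover, $Q$ meets $P$ in at most one vertex or in two consecutive vertices. So every vertex of $R\setminus Q$ reaches $s$ or $s'$ in $P-Q$. This proves the claim.

By maximality of $A$, some vertex of $R$ is not adjacent to $t$. By (F2), $t$ and a subpath of $P$ form a hole $C^*$. There are no 4-holes, so $m\ge2$.

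*Step 3: directing $R$.* By minimality of $R$, the sets
$$K_1=N(R\setminus\{r_m\})\cap A,\qquad K_2=N(R\setminus\{r_1\})\cap A$$
are cliques. We have $s\in K_1\setminus K_2$ and $s'\in K_2\setminus K_1$.

The graph $J[A]-(K_1\cap K_2)$ is connected. In it, take a shortest path from $K_1\setminus K_2$ to $K_2\setminus K_1$. The only neighbour in $R$ of its first vertex is $r_1$. The only neighbour in $R$ of its last vertex is $r_m$. Its interior has no neighbour in $R$. So this path and $R$ form a hole.

This hole has an open direction. Reversing $P$ if necessary, we may assume that all arcs $r_ir_{i+1}$ are open.

*Step 4: a hub of $C^*$.* Consider the component of $J[A\setminus N[s]]$ containing $s'$. Its neighbourhood in $J[A]$ lies in $N(s)$ and separates $s$ from $s'$, so it is not a clique. By (F1), $s$ lies on a hole $C$ of $J[A]$.

The set $K_1\cap C$ is a clique containing $s$. Hence $K_1\cap C\subseteq\{s,c\}$ for some neighbour $c$ of $s$ on $C$.

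Let $1\le i<m$, and suppose $r_i$ has a neighbour on $C$, as $r_1$ does. All its neighbours on $C$ lie in $\{s,c\}$. By Lemma 10, $r_i$ and $r_{i+1}$ have a common neighbour on $C$. This neighbour is not $s$, because $P$ is induced, so it is $c$. By induction, $c$ is adjacent to every vertex of $R$.

In particular $c\in K_2$. Also $c\ne s'$, since $c$ is adjacent to $s$. Thus $c$ is adjacent to $s'$. It is adjacent to $s$ and $t$ as well, so $c$ is a hub of $C^*$.

Now $t\in C^*$ is a hub of $C$, and $c\in C$ is a hub of $C^*$. Lemma 9 gives $p_{tc}+p_{ct}<1$, a contradiction.

**(b)** Suppose $B$ is a component of $J-N[C]$. The set $N(B)\subseteq N(C)$ separates $B$ from $C$, so it contains nonadjacent vertices $t,t'$. Take an induced $t$–$t'$ path with interior in $B$, and another with interior in $C$. Together they form a hole.

An open direction of this hole contains an arc from $t$ or $t'$ into $B$. Say this arc is $tb$. By (a), $t$ is not a hub of $C$. Lemma 10 then gives $b$ a neighbour on $C$, contrary to $b\in B$. ∎

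## 6. Hitting the remaining holes

Let $J$ be as in Lemma 11, and let $K$ be a nonempty clique of $J$. Let $d(v)$ be the minimum $x$-weight of a path in $J$ from $K$ to $v$, not counting its first vertex. Put $\rho^*=(1-3\varepsilon)/2$.

**Lemma 12.** The set $Z=\{v:d(v)\le\rho^*\}$ induces a chordal graph.

*Proof.* Fix a shortest-path forest rooted at $K$. Starting with $K$, add the vertices of $Z$ one at a time, each after its parent. Suppose that at some point the current set $U$ induces a chordal graph, but $U\cup\{v\}$ does not. Put $Y=N(v)\cap U$.

We first show that $J[Y]$ is connected. For $a,b\in Y$, let $W\subseteq U$ be the union of their forest paths from $K$. Then $J[W]$ is connected and
$$x(W\cup\{v\})<2\rho^*+3\varepsilon=1.$$
By the hole inequalities, $J[W\cup\{v\}]$ is chordal. By (F2), an induced $a$–$b$ path in $J[W]$ lies in $Y$.

Since $v$ lies on a hole of $J[U\cup\{v\}]$, some component $B$ of $J[U\setminus Y]$ has two nonadjacent neighbours $a,b\in Y$. For this $B$, choose such a pair at minimum distance in $J[Y]$. Let $P$ be a shortest $a$–$b$ path in $J[Y]$. Let $P'$ be an induced $a$–$b$ path with interior in $B$.

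Every inner vertex $c$ of $P$ has a neighbour in $B$. Otherwise (F1), applied to $c$ and the rest of the cycle $P\cup P'$, gives a hole in $J[U]$. The choice of $a,b$ therefore forces $P=a,c,b$ for a single vertex $c$.

By (F2) and the chordality of $J[U]$, the vertex $c$ is adjacent to all of $P'$. It is also adjacent to $v$. So $c$ is a hub of the hole formed by $P'$ and $v$, contradicting Lemma 11(a). ∎

Put $\kappa=1/(\rho^*-\varepsilon)=47/21$.

**Lemma 13.** Let $J$ be any induced subgraph of $G_1$, and let $K$ be a clique of $J$, possibly empty. One can find in polynomial time a set $X\subseteq V(J)\setminus K$ such that $J-X$ is chordal and
$$\omega(X)\le\kappa\sum_{v\in V(J)\setminus K}\omega(v)x_v.$$

*Proof.* If $J$ is chordal, return $\emptyset$. If $J$ has a universal vertex $u$, then $u$ lies on no hole, and we recurse on $(J-u,K\setminus\{u\})$.

Suppose $J$ has a clique cutset $Q$. Write $V(J)=V_1\cup V_2$, where $V_1\cap V_2=Q$ and the sets $V_1\setminus Q$ and $V_2\setminus Q$ are nonempty with no edge between them. We may assume $K\subseteq V_1$. Return the union of the solutions for $(J[V_1],K)$ and $(J[V_2],Q)$.

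This set hits every hole, since each hole lies in $V_1$ or in $V_2$. The weight bound holds because $V_1\setminus K$ and $V_2\setminus Q$ partition $V(J)\setminus K$.

In the remaining case, Lemmas 11 and 12 apply. If $K$ is empty, replace it by a single vertex, which only strengthens the claim. For $\rho\in[\varepsilon,\rho^*]$, put
$$X_\rho=\{v\in V(J):d(v)-x_v\le\rho<d(v)\}.$$
This set avoids $K$, since $d=0$ on $K$.

By Lemma 11(b), every hole has a vertex in $N[K]$, where $d<\varepsilon$. By Lemma 12, it also has a vertex with $d>\rho^*$. So it has an edge $uv$ with $d(u)\le\rho<d(v)$. Since $d(v)\le d(u)+x_v$, we get $v\in X_\rho$. Thus $X_\rho$ hits every hole.

For uniform $\rho$, we have $\Pr[v\in X_\rho]\le\kappa x_v$. Return the lightest of the $O(n)$ different sets $X_\rho$.

Each cutset step strictly decreases the total number of non-edges over all current subinstances. So there are $O(n^2)$ cutset steps, and the recursion takes polynomial time. ∎

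**Proof of Theorem 4.** Let $X_2$ be the set given by Lemma 13 for $(G_1,\emptyset)$, and put $X=X_0\cup X_1\cup X_2$. Then $G-X$ is chordal, and
$$\omega(X)\le47\sum_{v\in X_0}\omega(v)x_v+\Big(\frac{564}{13}+\frac{47}{21}\Big)M\le47\,\omega\cdot x.\qquad∎$$

This proves Theorem 1(a). Ptolemaic graphs are exactly the chordal graphs with no induced *gem*, that is, a four-vertex path together with a universal vertex (Howorka; see [4]). So Lemma 2 gives Theorem 1(b).

## 7. Distance-hereditary graphs

We use two results of Bandelt and Mulder [5].

- Every minimal non-distance-hereditary graph either has at most six vertices or is a cycle of length at least seven. No cycle of length at least five is distance-hereditary.
- Every distance-hereditary graph with at least two vertices has a vertex of degree at most one or a pair of *twins*. Twins are vertices $u,v$ with $N(u)\setminus\{v\}=N(v)\setminus\{u\}$.

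By Lemma 2, we may assume throughout this section that **every induced subgraph of $G$ on at most six vertices is distance-hereditary**.

### 7.1 An augmentation

Let $<$ be a linear order on the vertices of a graph $F$. Form $F^<$ by adding a *fill edge* $ab$ whenever $a,b$ are nonadjacent and have a common neighbour $c$ in $F$ with $c<a$ and $c<b$. Such a vertex $c$ is a *witness* of $ab$. The operation is performed once and is not iterated.

**Lemma 14.** If $F$ is distance-hereditary, then $F^<$ is chordal.

*Proof.* We prove a stronger statement by induction on $|V(F)|$. Give each vertex two numbers $\ell(v)\le h(v)$. Form $F^+$ by joining nonadjacent vertices $a,b$ whenever they have a common neighbour $c$, again called a witness, with
$$\ell(c)\le\min\{h(a),h(b)\}.$$
We claim that $F^+$ is chordal. The lemma is the case in which $\ell(v)=h(v)$ is the position of $v$ in the order. The claim is trivial for one vertex.

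Suppose $u$ has degree at most one. It witnesses nothing, so $F^+-u=(F-u)^+$ is chordal. If $u$ is isolated, we are done. Otherwise let $c$ be its neighbour. Every other $F^+$-neighbour $a$ of $u$ satisfies $a\in N_F(c)$ and $h(a)\ge\ell(c)$. So the neighbourhood of $u$ in $F^+$ is a clique, and $F^+$ is chordal.

Now suppose $u,v$ are twins with $h(u)\le h(v)$. Neither twin witnesses a fill edge incident with the other. Consequently $F^+-u$ is the augmentation of $F-u$ in which $\ell(v)$ is replaced by $\min\{\ell(u),\ell(v)\}$. It is chordal by induction. Likewise $F^+-v$ is chordal. So any hole of $F^+$ contains both twins.

Since $h(u)\le h(v)$, every $F^+$-neighbour of $u$ other than $v$ is an $F^+$-neighbour of $v$. A hole containing both twins must therefore be a 4-cycle $u,a,v,b$.

As $uv\notin E(F^+)$, every $c\in N_F(u)=N_F(v)$ has $\ell(c)>h(u)$. Hence no fill edge is incident with $u$, and $a,b\in N_F(u)$. Now $\ell(u)\le h(u)<\ell(a)\le h(a)$, and similarly $\ell(u)<h(b)$. So $ab\in E(F^+)$, a contradiction. ∎

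**Lemma 15.** If $G^<-X$ is chordal, then $G-X$ is distance-hereditary.

*Proof.* Otherwise $G-X$ has a hole $v_1,\dots,v_k$ with $k\ge7$. Choose an edge $v_iv_j$ of $G^<$ with $j-i\ge3$ and $j-i$ minimum. Such an edge exists, since $v_1v_k$ is a candidate.

In a chordal graph, every edge of a cycle forms a triangle with another vertex of that cycle. So some $v_l$ with $i<l<j$ is adjacent in $G^<$ to both $v_i$ and $v_j$. By minimality, $l-i\le2$ and $j-l\le2$.

Thus $v_i,\dots,v_j$ is an induced path of $G$ with three or four edges, and $v_iv_j$ is a fill edge. This path and a witness of $v_iv_j$ induce a subgraph of $G$ on at most six vertices that is not distance-hereditary, a contradiction. ∎

### 7.2 Choosing the order

For each order $<$ and each fill edge $e$ of $G^<$, let $\operatorname{wit}(e)$ be its first witness. Define a linear system $\Sigma(<)$ in variables $(x,p)$ as follows.

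- Require $p\ge0$, and $p_{uv}+p_{vu}=1$ on every edge of $G^<$.
- Include every local inequality of $\mathrm{LP}(G^<)$, with each $x_v$ replaced by
$$x_v+\sum_e x_{\operatorname{wit}(e)}. \tag{3}$$
The sum runs over the fill edges in those listed turns of the inequality that are centred at $v$.

Inspection of the table shows that the sum in (3) has at most four terms. The system has polynomial size and bounded integer coefficients.

**Lemma 16.** If $G-S$ is distance-hereditary, then for every order $<$ the indicator vector of $S$ extends to a solution of $\Sigma(<)$.

*Proof.* By Lemma 14, $(G-S)^<$ is chordal. Let $\prec$ list $S$ first, followed by a perfect elimination order of $(G-S)^<$. Let $p$ encode $\prec$.

Suppose a turn $(u,v,w)$ of $G^<$ is violated and $v\notin S$. Then $u,w\notin S$, and $uw$ is a non-edge of $(G-S)^<$. Since no turn of $(G-S)^<$ is violated, one of $vu,vw$ is missing from that graph. It is therefore a fill edge whose witnesses all lie in $S$.

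Hence (3) is at least 1 for every marked vertex, and Lemma 3 applies. ∎

For a vector $x$, let $<_x$ sort the vertices by nondecreasing $x$-value, with fixed tie-breaking. Call $x\in[0,1]^V$ *acceptable* if:

1. $x(C)\ge1$ for every hole $C$ of $G$ of length at least five; and
2. $x$ extends to a solution of $\Sigma(<_x)$.

**Lemma 17.** An acceptable $x$ with $\omega\cdot x\le\mathrm{opt}$ can be found in polynomial time.

*Proof.* We use the round-or-cut form of the ellipsoid method, as in [8]. Scale the weights to integers. For an integer $W$, let $\mathcal P_W$ be the set of $x\in[0,1]^V$ that satisfy condition 1 and $\omega\cdot x\le W$, and that extend to a solution of $\Sigma(<)$ for *every* order $<$.

This is a polytope defined by inequalities of polynomial encoding length. By Lemma 16, it is nonempty whenever $W\ge\mathrm{opt}$.

Given $x$, we can in polynomial time either verify that it is acceptable with $\omega\cdot x\le W$, or separate it from $\mathcal P_W$:

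- The box and budget constraints are checked directly.
- For condition 1, enumerate the induced paths $a,b,c,d$. For each, find a minimum $x$-weight $a$–$d$ path whose interior avoids $N[b]\cup N[c]$.
- For condition 2, solve $\Sigma(<_x)$ for $p$. If it is infeasible, an extreme-ray Farkas certificate gives an inequality violated by $x$ and valid for $\mathcal P_W$. Its encoding length is polynomial in $n$.

Given a separation oracle for such a polytope, the ellipsoid method finds a point in it or proves it empty in polynomial time [11, Theorem 6.4.1]. Run it with the test above, and stop as soon as a point passes. Until then, every answer is a valid separation answer, and every point of $\mathcal P_W$ passes.

So for every $W\ge\mathrm{opt}$, the run finds an acceptable point of cost at most $W$. Now use binary search, keeping a failing lower budget and a successful upper budget, initially $-1$ and $\omega(V)$. It ends with a successful budget $W$ for which $W-1$ fails. Hence $W\le\mathrm{opt}$. ∎

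**Proof of Theorem 1(c).** Take $x$ from Lemma 17, write $<$ for $<_x$, and compute $p$ such that $(x,p)$ solves $\Sigma(<)$. We show that $(5x,p)$ is feasible for $\mathrm{LP}(G^<)$.

A witness has $x$-value at most that of either end of its fill edge. So (3) is at most $5x_v$, and all local inequalities hold.

Let $C$ be a hole of $G^<$. Let $U$ consist of its vertices and the chosen witnesses of its fill edges. Direct $C$ and charge each witness to the tail of its edge. This gives $x(U)\le2x(C)$.

The cycle $C$ is also a hole of $G[U]^<$, so by Lemma 14 the graph $G[U]$ is not distance-hereditary. It therefore contains a hole of length at least seven, and $x(U)\ge1$. Hence $5x(C)\ge1$.

Theorem 4 now gives a set $X$ such that $G^<-X$ is chordal and
$$\omega(X)\le47\cdot5\,\omega\cdot x\le235\,\mathrm{opt}.$$
By Lemma 15, $G-X$ is distance-hereditary. ∎

## 8. Concluding remark

We have not optimized the constants. All three problems are at least as hard to approximate as Vertex Cover: complete each edge to a 5-cycle using three new vertices of prohibitive weight, and note that deleting a vertex cover leaves a forest. So under the Unique Games Conjecture, every constant ratio below 2 is NP-hard [13]. The optimal constants remain open.
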